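\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\balg}{\bar{\mathcal{A}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{claim}{Claim}

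\begin{document}

\title{Sample Complexity of Convex Optimization and Learning in Arbitrary Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many samples are needed to minimize the expectation of a convex Lipschitz loss, for every norm and every bounded convex constraint set. The minimax excess risk lies between $1/6$ and $2$ times the Rademacher complexity of the \emph{linear} losses. Thus convex losses are no harder to learn than linear ones. The optimal estimator averages empirical minimizers over subsamples and does not depend on the norm. We also find the optimal dependence on the confidence level and the optimal duality gap for saddle-point problems. As an application, we exhibit problems that are learnable at the rate $m^{-1/2}$ but defeat mirror descent and regularized empirical risk minimization, whatever the regularizer. This answers a question of Srebro, Sridharan, and Tewari in the negative. A second application gives the optimal agnostic rate for adversarially robust classification.
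\end{abstract}

\section{Introduction.}

A basic task of learning theory is to express the sample complexity of a problem in terms of its geometry. For binary classification, the VC dimension does this. Our subject is the corresponding question for \emph{stochastic convex optimization}:
\begin{equation}\label{eq:pop}
\min_{x\in\cX}\; f(x)\qquad\text{where}\qquad f(x)=\EE_{z\sim P}[f(x,z)].
\end{equation}
Here $\cX$ is a convex set, and each loss $f(\cdot,z)$ is convex and $1$-Lipschitz in some norm $\|\cdot\|$. The learner sees the losses of an i.i.d.\ sample $S=(z_1,\dots,z_m)$ and returns a point $\hat x\in\cX$. Let $\cM_m$ be the smallest expected excess risk $\EE f(\hat x)-\inf f$ that can be guaranteed over all such problems. How does $\cM_m$ depend on $\cX$ and on the norm?

For linear losses the answer is classical. The empirical risk $f_S=\frac1m\sum_i f(\cdot,z_i)$ approximates $f$ uniformly at the rate
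\begin{equation}\label{eq:rad}
\cR_m:=\frac1m\,\sup_{\|g_1\|_*,\dots,\|g_m\|_*\le1}\;\EE_\eps\,\sup_{x\in\cX}\,\sum_{i=1}^m\eps_i\ip{g_i}{x},
\end{equation}
where $\eps_i$ are independent random signs. No learner does better, up to a constant. This reasoning breaks down for convex losses. Already on the unit ball of a Hilbert space, uniform convergence fails, and empirical risk minimization (ERM) can have constant excess risk \cite{SSSS,Feldman}.

The established remedy is regularization. Suppose that some function $\Phi$ is $1$-strongly convex in the given norm and varies by at most $D$ on $\cX$. Then mirror descent \cite{NY} and ERM regularized by a multiple of $\Phi$ \cite{SSSS} both show
\begin{equation}\label{eq:md}
\cM_m=O\big(\sqrt{D/m}\big).
\end{equation}
Uniformly convex functions give similar bounds with other exponents. Whether such functions exist is governed by a variant of \eqref{eq:rad} in which $g_i$ may depend on $\eps_1,\dots,\eps_{i-1}$. In the language of Banach spaces, the known upper bounds depend on martingale type, while the known lower bounds depend on Rademacher type. The two agree in the familiar $\ell_p$ geometries. In general, however, the upper bound may be vacuous while the lower bound is of order $m^{-1/2}$.

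Srebro, Sridharan, and Tewari \cite{SST} proved that mirror descent is nearly optimal for \emph{online} convex optimization in general geometries. They asked whether the same is true for statistical learning, in which case every learnable convex problem could be learned by one pass of mirror descent.

In this work we close the gap, and we find that the lower bound is the correct one. Our main result (Theorems~\ref{thm:exp} and~\ref{thm:lower}) states that for every set, norm, and sample size,
\begin{equation}\label{eq:main}
\tfrac16\,\cR_m\;\le\;\cM_m\;\le\;2\,\cR_m.
\end{equation}
Moreover, for small $\gamma$, the best excess risk that can be guaranteed with probability $1-\gamma$ is
\begin{equation}\label{eq:mainhp}
\Theta\left(\cR_m+B\min\Big\{1,\sqrt{\tfrac{\log(1/\gamma)}{m}}\Big\}\right),
\end{equation}
where $B$ is the diameter of $\cX$ and the implied constants are numerical. The quantity $\cR_m$ also determines the optimal expected duality gap in convex-concave games (Theorem~\ref{thm:saddle}).

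Our method shares its use of stability with the work of Davis and Drusvyatskiy \cite{DD} on subgradient estimation, where uniform convergence is likewise unavailable. They smooth the risk by infimal convolution, show that the resulting solution map is stable under a change of one observation, and then apply martingale concentration. Their smoothing kernel is a strongly convex Bregman divergence, which is exactly what a general geometry lacks. Our estimator can also be described by an infimal convolution, in which the data supply the kernel: the empirical risks of all subsamples are convolved with one another. The resulting envelope is minimized by
\[
\balg(S)=2^{-m}\sum_{I\subseteq\{1,\dots,m\}}\alg(S_I),
\]
where $\alg(S_I)$ is an empirical minimizer for the subsample indexed by $I$. This is a form of bagging \cite{Breiman}. The key observation is that the worst-case stability of such an average is dual to \eqref{eq:rad}, and so \emph{equals} $\cR_m$. The estimator has no tuning parameter, and it is optimal for all norms at once.

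We illustrate the result with two examples. The first is optimization over measures on the line, with losses that are Lipschitz in the Kolmogorov distance. Here \eqref{eq:main} gives the dimension-independent rate $4/\sqrt m$. In contrast, we prove that in high dimension every first-order method and every regularized ERM has constant excess risk. This settles the question of \cite{SST} in the negative. The second example is adversarially robust classification, where we obtain the same agnostic rate as in the absence of an adversary.

Section~\ref{sec:prelim} collects the properties of $\cR_m$ that we need, and Section~\ref{sec:setting} states the assumptions and defines the estimator. Section~\ref{sec:rates} proves the upper and lower bounds. Section~\ref{sec:beyond} contains the two illustrations.

\subsection*{Related literature.}

Minimax rates for \eqref{eq:pop} are known in many specific geometries, including $\ell_p$ balls \cite{NY} and quadratically convex sets \cite{LD}. The role of martingale type was identified in \cite{ST,SST}. Sridharan \cite{Sridharan} extended the near-optimality of mirror descent to the statistical setting under additional hypotheses on the space. The closest result in complete generality is due to Carmon, Livni, and Yehudayoff \cite{CLY}. On the unit ball of any norm on $\R^d$, they bound the excess risk of ERM by $\cR_m+d/m$, up to logarithmic factors. The term $d/m$ cannot be avoided by ERM \cite{Feldman}; the estimate \eqref{eq:main} removes it by averaging. Our lower bounds use standard constructions, as in \cite{NY,Sridharan}, and the new content of \eqref{eq:main} is the upper bound. When the error is measured by the size of a subgradient instead, some dependence on dimension is necessary even in the Euclidean norm \cite{ADS}.

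The passage from stability to generalization goes back to \cite{BE,SSSS}. Soloff, Barber, and Willett \cite{SBW,SBW2} showed that bagging stabilizes an arbitrary algorithm with bounded outputs, first on the real line and then in Hilbert and certain Banach spaces. Theorem~\ref{thm:stab} is a version of their principle that is exact in every norm. Larsen \cite{Larsen} proved that bagging is optimal for realizable classification. To obtain high probability bounds, we use the forward and backward martingale argument of Aden-Ali, Cherapanamjeri, Shetty, and Zhivotovskiy \cite{ACSZ}; see also \cite{DKY} for the agnostic case.

Montasser, Hanneke, and Srebro \cite{MHS} proved that VC classes are robustly learnable, with a sample size that may be exponential in the VC dimension. We also recall a recent preprint of Montasser \cite{Montasser}, which we have not been able to consult, that obtains linear dependence by bagging robust empirical minimizers. We therefore claim no priority for that dependence, or for the use of bagging in that problem. The purpose of Section~\ref{sec:robust} is to derive the agnostic rate, with no logarithmic factors, from the general theorem.

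\section{Preliminaries.}\label{sec:prelim}

Let $(V,\|\cdot\|)$ be a real normed space, possibly of infinite dimension, and let $\|\cdot\|_*$ be the dual norm. We fix a convex set $\cX\subset V$ with diameter $B\in(0,\infty)$ and write
\[
\sigma(g):=\sup_{x\in\cX}\ip{g}{x}
\]
for its support function. A symmetric set $\cG$ of linear functionals is \emph{norming} if $\|x\|=\sup_{g\in\cG}\ip gx$ for all $x\in V$. The dual unit ball is norming by the Hahn--Banach theorem. The vector $\eps$ is always uniformly distributed on a cube $\{\pm1\}^m$.

The following formula connects Rademacher complexity to stability.

\begin{lem}[Dual formula]\label{lem:dual}
We have
\begin{equation}\label{eq:dual}
\cR_m=\sup_{u\colon\{\pm1\}^m\to\cX}\;\frac1m\sum_{i=1}^m\big\|\EE_\eps[\eps_i\,u(\eps)]\big\|.
\end{equation}
Moreover, the value of \eqref{eq:rad} is unchanged if the $g_i$ are restricted to a norming set.
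\end{lem}
\begin{proof}
Let $\cG$ be norming. Choosing a point of $\cX$ separately for each $\eps$ gives
\[
\sup_{g_1,\dots,g_m\in\cG}\EE_\eps\,\sigma\Big(\sum_i\eps_ig_i\Big)=\sup_{g_1,\dots,g_m\in\cG}\;\sup_u\;\sum_i\big\langle g_i,\EE_\eps[\eps_iu(\eps)]\big\rangle .
\]
Now exchange the two suprema and maximize over each $g_i$. The result does not depend on $\cG$.
\end{proof}

We will also compare different sample sizes. The proof of the next lemma is routine and appears in Appendix~\ref{sec:growth}.

\begin{lem}[Growth]\label{lem:growth}
The sequence $\cR_m$ is nonincreasing, and $m\cR_m$ is nondecreasing. For $1\le t\le m$ we have
\[
\cR_{3m}\ge\tfrac12\cR_m,\qquad \cR_t\le2\sqrt{m/t}\;\cR_m,\qquad \cR_m\ge B/\sqrt{8m}.
\]
\end{lem}

\section{Problem setting.}\label{sec:setting}

Let $P$ be a distribution on a measurable space $\Omega$. We study problem \eqref{eq:pop} under the following assumptions.
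\begin{enumerate}
\item[(A1)] (\textbf{Geometry}) The set $\cX\subset V$ is convex and separable, with diameter $B\in(0,\infty)$.
\item[(A2)] (\textbf{Losses}) Each function $f(\cdot,z)$ is convex and $1$-Lipschitz on $\cX$, and each function $f(x,\cdot)$ is integrable.
\item[(A3)] (\textbf{Base Rule}) The measurable map $\alg$ assigns a point of $\cX$ to every finite sample $S$, including the empty one. It ignores the order of the sample, and for some $\eta\ge0$ it satisfies
\[
\sum_{z\in S}\big[f(\alg(S),z)-f(y,z)\big]\le\eta\,|S|\qquad\text{for all }y\in\cX.
\]
\end{enumerate}
Sums over a sample count multiplicities. Separability serves only to avoid questions of measurability, and other Lipschitz constants are handled by rescaling the norm. Assumption (A3) is no restriction. For any $\eta>0$, one may fix a dense sequence in $\cX$ and let $\alg(S)$ be its first element that satisfies the inequality.

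\begin{example}[Standard geometries]
On the unit ball of a Hilbert space we have $\cR_m\le1/\sqrt m$. On the unit ball of $\ell_1^d$ we have $\cR_m\le\sqrt{2\log(2d)/m}$. In these cases \eqref{eq:main} recovers the known rates, using the same estimator for both.
\end{example}

\begin{example}[Kolmogorov geometry]\label{ex:kol}
Regard $x\in\R^d$ as a signed measure on $\{1,\dots,d\}$ and write $x(J)=\sum_{j\in J}x_j$. Set
\[
\cX=\{x:\|x\|_1\le1\},\qquad \|x\|=\max_{1\le k\le d}\,\big|x(\{1,\dots,k\})\big|.
\]
The indicators of initial segments and their negatives form a norming set. If $g_i$ is the indicator of $\{1,\dots,k_i\}$, then
\[
\sigma\Big(\sum_i\eps_ig_i\Big)=\max_j\Big|\sum_{i:\,k_i\ge j}\eps_i\Big|.
\]
After the $k_i$ are sorted, the right side is at most the largest absolute value of a simple random walk with $m$ steps. Doob's inequality and Lemma~\ref{lem:dual} give $\cR_m\le2/\sqrt m$ for every $d$.
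\end{example}

\subsection{The minimax risk.}

An \emph{instance} is a loss and a distribution satisfying (A2). An \emph{estimator} is a measurable, possibly randomized, map from the functions $f(\cdot,z_1),\dots,f(\cdot,z_m)$ to a point $\hat x\in\cX$. We define
\[
\cM_m:=\inf_{\text{estimators}}\;\sup_{\text{instances}}\;\Big(\EE f(\hat x)-\inf_\cX f\Big).
\]

\subsection{Smoothing by subsamples.}

For $S=(z_1,\dots,z_m)$, let $S^{-i}$ be the sample with $z_i$ deleted, and let $S_\eps$ consist of those $z_i$ with $\eps_i=1$. The \emph{smoothed rule} is
\begin{equation}\label{eq:bag}
\balg(S):=\EE_\eps\big[\alg(S_\eps)\big].
\end{equation}
This is a finite convex combination, so it lies in $\cX$. For the empty sample we set $\balg=\alg$.

To compare \eqref{eq:bag} with the proximal map used in \cite{DD}, consider the envelope
\[
x\;\mapsto\;\inf\Big\{\EE_\eps\sum_{z\in S_\eps}f(u(\eps),z)\;:\;u\colon\{\pm1\}^m\to\cX,\ \ \EE_\eps u(\eps)=x\Big\}.
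\]
The Moreau envelope is the infimal convolution of the risk with a fixed quadratic. The function above is, up to scaling, the infimal convolution of the $2^m$ subsample risks. When $\eta=0$, the point $\balg(S)$ minimizes it.

\section{Minimax Rates.}\label{sec:rates}

This section proves \eqref{eq:main} and \eqref{eq:mainhp}. Theorem~\ref{thm:stab} is a deterministic stability estimate, and Theorem~\ref{thm:exp} converts it into a bound on the expected risk. Theorem~\ref{thm:hp} passes to high probability, and Theorem~\ref{thm:lower} shows that both bounds are optimal. We then treat Banach spaces and saddle-point problems.

\begin{thm}[Stability of the smoothed rule]\label{thm:stab}
Let $\alg$ be any map from samples to $\cX$, and let $S$ be any sample of size $m\geq 1$. Then
\begin{equation}\label{eq:stab}
\frac1m\sum_{i=1}^m\big\|\balg(S)-\balg(S^{-i})\big\|\le\cR_m .
\end{equation}
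Consequently, any convex $1$-Lipschitz functions $h_1,\dots,h_m$ on $\cX$ satisfy
\begin{equation}\label{eq:transfer}
\frac1m\sum_{i=1}^m h_i\big(\balg(S^{-i})\big)\le\frac2m\,\EE_\eps\Big[\sum_{i:\,\eps_i=1}h_i\big(\alg(S_\eps)\big)\Big]+2\cR_m .
\end{equation}
\end{thm}
\begin{proof}
Set $u(\eps)=\alg(S_\eps)$ and $x_i^\pm=\EE_\eps[u(\eps)\mid\eps_i=\pm1]$. Given $\eps_i=-1$, the sample $S_\eps$ is a uniformly random subsample of $S^{-i}$. Hence $x_i^-=\balg(S^{-i})$. Since $\balg(S)=\frac12(x_i^++x_i^-)$, we obtain
\[
\balg(S)-\balg(S^{-i})=\tfrac12(x_i^+-x_i^-)=\EE_\eps[\eps_iu(\eps)].
\]
Thus \eqref{eq:stab} follows from Lemma~\ref{lem:dual}. Next, Lipschitz continuity and Jensen's inequality give
\[
h_i(x_i^-)\le h_i(x_i^+)+\|x_i^+-x_i^-\|\le2\,\EE_\eps\big[\mathbf 1_{\{\eps_i=1\}}h_i(u(\eps))\big]+2\,\big\|\balg(S)-\balg(S^{-i})\big\|.
\]
Averaging over $i$ and using \eqref{eq:stab} proves \eqref{eq:transfer}.
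\end{proof}

If the entries of $S$ are distinct, then every map $u$ arises from some rule $\alg$. By Lemma~\ref{lem:dual}, the right side of \eqref{eq:stab} therefore cannot be decreased. The point of \eqref{eq:transfer} is that its left side tests $h_i$ at a point computed without $z_i$, whereas its right side involves only points computed with $z_i$.

\begin{thm}[Expected excess risk]\label{thm:exp}
Assume (A1)--(A3). Every sample $S$ of size $m\geq 1$ and every $y\in\cX$ satisfy
\begin{equation}\label{eq:loo}
\frac1m\sum_{i=1}^m\Big[f\big(\balg(S^{-i}),z_i\big)-f(y,z_i)\Big]\le2\cR_m+\eta .
\end{equation}
If $S$ is drawn i.i.d.\ from $P$, then
\begin{equation}\label{eq:exp}
\EE f\big(\balg(S)\big)-\inf_\cX f\le2\cR_{m+1}+\eta .
\end{equation}
In particular, $\cM_m\le2\cR_m$.
\end{thm}
\begin{proof}
Apply \eqref{eq:transfer} with $h_i=f(\cdot,z_i)-f(y,z_i)$. By (A3), the first term on its right side is at most $\frac2m\eta\,\EE_\eps|S_\eps|=\eta$. This proves \eqref{eq:loo}.

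Now apply \eqref{eq:loo} to an i.i.d.\ sample of size $m+1$. Each observation is independent of the other $m$, so every summand has expectation $\EE f(\balg(z_1,\dots,z_m))-f(y)$. Taking the supremum over $y$ gives \eqref{eq:exp}. The last assertion follows from $\cR_{m+1}\le\cR_m$, since a base rule exists for every $\eta>0$.
\end{proof}

In finite dimensions there is no need to enumerate all subsamples. If $V=\R^d$, John's theorem provides a Euclidean norm $|\cdot|$ with $\|x\|\le|x|\le\sqrt d\,\|x\|$. By a variance computation, the mean of $q$ independent copies of $\alg(S_\eps)$ lies within expected distance $B\sqrt{d/q}$ of $\balg(S)$. For $q=8dm$ this is at most $\cR_m$, by Lemma~\ref{lem:growth}. Hence $8dm$ calls to an ERM solver achieve excess risk $3\cR_m+\eta$ in every norm.

We next turn to high probability bounds. The estimate \eqref{eq:stab} controls only an average of differences, and so it is too weak for McDiarmid's inequality. Following \cite{ACSZ}, we instead average over the initial segments of the sample. Define
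\[
x_t:=\balg(z_1,\dots,z_{t-1})\quad\text{for }t=1,\dots,m,\qquad\text{and}\qquad\hat x:=\frac1m\sum_{t=1}^mx_t .
\]

\begin{thm}[Concentration of the excess risk]\label{thm:hp}
Assume (A1)--(A3) and fix $\gamma\in(0,1)$.
\begin{enumerate}
\item If $z_1,\dots,z_m$ is a uniformly random ordering of a fixed list, then for each $y\in\cX$, with probability at least $1-\gamma$,
\begin{equation}\label{eq:regret}
\sum_{t=1}^m\big[f(x_t,z_t)-f(y,z_t)\big]\le m(8\cR_m+\eta)+B\sqrt{2m\log(1/\gamma)}.
\end{equation}
\item If $z_1,\dots,z_m$ are drawn i.i.d.\ from $P$, then with probability at least $1-\gamma$,
\begin{equation}\label{eq:hp}
f(\hat x)-\inf_\cX f\le8\cR_m+\eta+B\sqrt{\frac{8\log(2/\gamma)}{m}}.
\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
Set $\xi_t=f(x_t,z_t)-f(y,z_t)$, and note that $\xi_t\in[-B,B]$.

For the first assertion, let $\pi$ be the random permutation, and let $\mathcal F_t$ be the $\sigma$-algebra generated by $\pi(t+1),\dots,\pi(m)$. These $\sigma$-algebras increase as $t$ decreases. Since $\balg$ ignores order, $\xi_t$ is $\mathcal F_{t-1}$-measurable. Given $\mathcal F_t$, the set $\{\pi(1),\dots,\pi(t)\}$ is known and $\pi(t)$ is uniformly distributed on it. Therefore \eqref{eq:loo} yields
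\[
\EE[\xi_t\mid\mathcal F_t]\le2\cR_t+\eta .
\]
The Azuma--Hoeffding inequality, applied in the order $t=m,\dots,1$, shows that with probability at least $1-\gamma$,
\[
\sum_{t=1}^m\big(\xi_t-\EE[\xi_t\mid\mathcal F_t]\big)\le B\sqrt{2m\log(1/\gamma)}.
\]
Lemma~\ref{lem:growth} gives $\sum_{t\le m}\cR_t\le2\sqrt m\,\cR_m\sum_{t\le m}t^{-1/2}\le4m\cR_m$, and \eqref{eq:regret} follows.

For the second assertion, observe that a random reordering does not change the law of an i.i.d.\ sample. Thus \eqref{eq:regret} remains valid. In the forward direction we have $\EE[\xi_t\mid z_1,\dots,z_{t-1}]=f(x_t)-f(y)$. The Azuma--Hoeffding inequality now shows that with probability at least $1-\gamma/2$,
\[
\sum_{t=1}^m\big[f(x_t)-f(y)\big]\le\sum_{t=1}^m\xi_t+B\sqrt{2m\log(2/\gamma)}.
\]
Combine this with \eqref{eq:regret} at level $\gamma/2$ and use the convexity of $f$. We obtain \eqref{eq:hp} with $f(y)$ in place of $\inf f$. Finally, let $f(y)$ decrease to $\inf f$. The exceptional events increase, so their union also has probability at most $\gamma$.
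\end{proof}

Both upper bounds are matched by linear losses.

\begin{thm}[Lower bounds]\label{thm:lower}
Assume (A1). Then $\cM_m\ge\cR_m/6$, even if only linear losses are allowed. Moreover, for every estimator and every $\gamma\in(0,e^{-8}]$, there is an instance with linear losses on which, with probability greater than $\gamma$,
\[
f(\hat x)-\inf_\cX f>\max\Big\{\frac{\cR_m}{14},\frac{\theta B}{4}\Big\},\qquad\text{where}\quad\theta:=\min\Big\{\frac12,\sqrt{\frac{\log(1/\gamma)}{8m}}\Big\}.
\]
\end{thm}
\begin{proof}
Fix $g_1,\dots,g_{3m}$ in the dual unit ball and draw random signs $\eps_1,\dots,\eps_{3m}$. Let $z$ be uniform on $\{1,\dots,3m\}$ and set $f(x,z)=-\eps_z\ip{g_z}{x}$. With $v=\frac1{3m}\sum_j\eps_jg_j$, the excess risk is $\cE=\sigma(v)-\ip{v}{\hat x}$.

Let $J$ be the set of sampled indices, so that $|J|\le m$. Given the sampled indices, the signs outside $J$ are independent of $\hat x$. Therefore
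\[
3m\,\EE\ip v{\hat x}=\EE\sum_{j\in J}\eps_j\ip{g_j}{\hat x}\le\EE\,\sigma\Big(\sum_{j\in J}\eps_jg_j\Big)\le m\cR_m .
\]
We can choose the $g_j$ so that $\EE\sigma(v)$ is arbitrarily close to $\cR_{3m}\ge\cR_m/2$. Hence $\cM_m\ge\cR_m/2-\cR_m/3=\cR_m/6$.

For the second assertion it suffices to treat the two terms in the maximum separately. Choose the $g_j$ so that $\EE\cE\ge\cR_m/7$. We have $0\le\cE\le Z:=\sigma(v)+\sigma(-v)$ and $\EE Z\le2\cR_m$. Changing one sign changes $Z$ by at most $2B/(3m)$. The Efron--Stein inequality and Lemma~\ref{lem:growth} give $\mathrm{Var}\,Z\le B^2/(3m)\le\frac83\cR_m^2$. Thus $\EE\cE^2\le7\cR_m^2$, and the Cauchy--Schwarz inequality yields
\[
\PP\big(\cE>\cR_m/14\big)\ge\frac{(\cR_m/14)^2}{7\cR_m^2}=\frac1{1372}>e^{-8}.
\]
The same bound must hold for some fixed choice of the signs.

Finally, choose $g$ in the dual unit ball with $\sigma(g)+\sigma(-g)>B/2$. Let $f(x,z)=z\ip gx$, where $z\in\{\pm1\}$ has mean $\pm\theta$ under $P_\pm$. The excess risks of any point in these two instances add up to more than $\theta B/2$, so one of them exceeds $\theta B/4$. On the other hand,
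\[
\mathrm{KL}(P_+^m\,\|\,P_-^m)=m\theta\log\frac{1+\theta}{1-\theta}\le4m\theta^2\le\tfrac12\log(1/\gamma).
\]
The Bretagnolle--Huber inequality \cite[Chapter 2]{Tsybakov} states that $Q(A)+Q'(A^c)\ge\frac12e^{-\mathrm{KL}(Q\|Q')}$ for every event $A$. Hence, in one of the two instances, the excess risk exceeds $\theta B/4$ with probability at least $\sqrt\gamma/4>\gamma$.
\end{proof}

The excess risk never exceeds $B$, so Theorems~\ref{thm:hp} and~\ref{thm:lower} together prove \eqref{eq:mainhp} for $\gamma\le e^{-8}$.

\subsection*{Unit balls of Banach spaces.}

A Banach space has \emph{type} $p\in(1,2]$ if there is a constant $T$ with $\EE\|\sum_i\eps_iv_i\|\le T(\sum_i\|v_i\|^p)^{1/p}$ for all finite families $(v_i)$. It has \emph{nontrivial type} if this holds for some such $p$.

\begin{cor}[Learnable Banach spaces]\label{cor:banach}
Let $\cX$ be the unit ball of a separable Banach space $V$. If $V$ has nontrivial type, then $\cM_m=O(m^{-a})$ for some $a>0$. Otherwise $\cM_m\ge1/6$ for all $m$.
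\end{cor}
\begin{proof}
We use two classical facts \cite[Chapter 10]{Pisier}. First, $V$ has nontrivial type if and only if $V^*$ does. Second, a space without nontrivial type contains almost isometric copies of $\ell_1^m$ for every $m$. Here $\sigma=\|\cdot\|_*$. If $V^*$ has type $p$, then $\cR_m\le Tm^{1/p-1}$. If $V^*$ has no nontrivial type, then $\cR_m=1$. Now apply \eqref{eq:main}.
\end{proof}

In the adversarial online model, sublinear regret on the unit ball is possible only in super-reflexive spaces \cite{ST,Pisier}. James \cite{James} constructed a nonreflexive space of type $2$. On its unit ball, convex Lipschitz losses are therefore learnable from samples but not online.

\subsection*{Saddle-point problems.}

Suppose now that $\cX=\cX_1\times\cX_2$ is a product of compact convex sets in finite-dimensional normed spaces, and that $\|x\|=\|x_1\|+\|x_2\|$. By Lemma~\ref{lem:dual}, $\cR_m$ is the sum of the complexities of the two factors. Let the payoff $\ell(x_1,x_2,z)$ be convex in $x_1$, concave in $x_2$, $1$-Lipschitz in $x$, and integrable in $z$. Define
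\[
\phi(x,y,z)=\ell(x_1,y_2,z)-\ell(y_1,x_2,z),\quad\phi(x,y)=\EE_z\phi(x,y,z),\quad\gap(x)=\max_{y\in\cX}\phi(x,y).
\]
The function $\phi$ is convex in $x$, concave in $y$, and $1$-Lipschitz in each of them. Let $\alg(S)$ be a saddle point of the empirical game, selected measurably and without regard to order. Thus
\begin{equation}\label{eq:empsaddle}
\sum_{z\in S}\phi(\alg(S),y,z)\le0\qquad\text{for all }y\in\cX .
\end{equation}
The new difficulty is that the maximizer in $\gap(\hat x)$ depends on the sample. A second averaging step allows us to stabilize it as well.

\begin{thm}[Duality gap]\label{thm:saddle}
Let $S$ be an i.i.d.\ sample of size $m$, and let $\hat x$ be the mean of $\balg$ over all subsamples of $S$ of size $\lfloor m/2\rfloor$. Then $\EE\,\gap(\hat x)\le8\cR_m$. No estimator has worst-case expected gap below $\cR_m/6$.
\end{thm}
\begin{proof}
For linear payoffs the gap is the excess risk of a linear loss on $\cX$, so the lower bound follows from Theorem~\ref{thm:lower}.

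For the upper bound, set $t=\lfloor m/2\rfloor+1$ and $k=m-t+1$. Both numbers lie in $[m/2,m]$, so $\cR_t$ and $\cR_k$ are at most $2\cR_m$. Let $Y$ be a maximizer of $\phi(\hat x,\cdot)$, chosen as a measurable function of $\hat x$. Then $Y$ is a symmetric function of the sample. Consider the Doob martingale $Y_s=\EE[Y\mid z_1,\dots,z_s]\in\cX$.

\begin{claim}\label{cl:doob}
We have $\EE\|Y_t-Y_{t-1}\|\le2\cR_k$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:doob}]
Condition on $z_1,\dots,z_{t-1}$. Choose a measurable map $g$ into the dual unit ball with $\ip{g(z_t)}{Y_t-Y_{t-1}}=\|Y_t-Y_{t-1}\|$. Let $z_j'$ be independent copies of the observations. By the symmetry of $Y$, for each $j=t,\dots,m$ we have
\[
\EE\|Y_t-Y_{t-1}\|=\EE\ip{g(z_j)}{Y-Y_{t-1}}=\EE\ip{g(z_j)-g(z_j')}{Y}.
\]
Sum over $j$. The differences $g(z_j)-g(z_j')$ are independent and symmetric, so we may multiply them by random signs. This gives
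\[
k\,\EE\|Y_t-Y_{t-1}\|\le\EE\,\sigma\Big(\sum_{j=t}^m\eps_j\big(g(z_j)-g(z_j')\big)\Big)\le2k\cR_k.\qedhere
\]
\end{proof}

Set $x=\balg(z_1,\dots,z_{t-1})$. We have
\begin{align}
\EE\,\gap(\hat x)=\EE\phi(\hat x,Y)&\le\EE\phi(x,Y)\label{eq:s1}\\
&\le\EE\phi(x,Y_{t-1})=\EE\phi(x,Y_{t-1},z_t)\label{eq:s2}\\
&\le\EE\phi(x,Y_t,z_t)+2\cR_k.\label{eq:s3}
\end{align}
Here \eqref{eq:s1} uses convexity in the first argument and the symmetry of $Y$. Step \eqref{eq:s2} uses concavity in the second argument and the independence of $z_t$ from $(x,Y_{t-1})$. Step \eqref{eq:s3} uses Claim~\ref{cl:doob}. Since $Y_t$ is a symmetric function of $T=(z_1,\dots,z_t)$, we also have
\[
\EE\phi(x,Y_t,z_t)=\EE\Big[\frac1t\sum_{i=1}^t\phi\big(\balg(T^{-i}),Y_t,z_i\big)\Big]\le2\cR_t .
\]
The last inequality holds for each fixed $T$, by \eqref{eq:empsaddle} and by \eqref{eq:transfer} with $h_i=\phi(\cdot,Y_t,z_i)$. Thus $\EE\,\gap(\hat x)\le2\cR_t+2\cR_k\le8\cR_m$.
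\end{proof}

\section{Learning Beyond Regularization.}\label{sec:beyond}

The results of Section~\ref{sec:rates} are most informative when $\cX$ supports no strongly convex function of moderate range, so that \eqref{eq:md} says little. We now examine two such problems.

\subsection{Illustration I: Failure of Mirror Descent and of Regularized ERM.}\label{sec:sep}

We compare the smoothed rule with two families of methods, both of which may be randomized.

A \emph{local method with $q$ queries} adaptively makes $q$ queries and then outputs a point of $\cX$. A query consists of one of the sampled losses and a point of $\cX$. The answer depends only on the restriction of that loss to an arbitrarily small neighborhood of the point. One pass of mirror descent, with any mirror map and any step sizes, is a local method with $m$ queries.

A \emph{regularized ERM} returns a minimizer of $f_S+r$ over $\cX$, where $r\colon\cX\to\R\cup\{\infty\}$ is proper and lower semicontinuous. The regularizer need not be convex. It may depend on $m$ and $d$, but not on the sample.

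\begin{thm}[Separation]\label{thm:sep}
In the geometry of Example~\ref{ex:kol}, the following hold.
\begin{enumerate}
\item (\textbf{Smoothed rule}) For all $d$ and $m$ and every instance, $\EE f(\balg(S))-\inf f\le4/\sqrt m+\eta$.
\item (\textbf{Local methods}) For every $q$ there is a dimension $d$ in which every local method with $q$ queries has, on some instance, excess risk at least $3/8$ with probability at least $1/2$.
\item (\textbf{Regularization}) For every $m$ there is a dimension $d$ in which every regularized ERM has, on some instance, excess risk at least $1/100$ with probability at least $1/6$.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion combines Theorem~\ref{thm:exp} with Example~\ref{ex:kol}. For the other two we take $d=N^L$ and arrange intervals of $\{1,\dots,d\}$ in a tree of depth $L$. The root is the whole set, and each interval that is not a singleton is split into $N$ children of equal length. We use repeatedly that $|x(J)|\le2\|x\|$ for every interval $J$.

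\medskip\noindent\emph{Local methods.} We adapt the classical construction of \cite{NY}. Set $L=q+1$, $N=8L^2$, and $\tau=1/(8L)$. Let $J_0\supset J_1\supset\dots\supset J_L$ be a uniformly random branch of the tree, and define
\[
F_t(x)=\max_{1\le l\le t}\Big\{\tfrac12\big(1-x(J_l)\big)-l\tau\Big\}.
\]
These functions are convex and $1$-Lipschitz. In our instance every loss equals $F_L$. Write $|x|(J)=\sum_{j\in J}|x_j|$. If $|x|(J_t)<2\tau$, then each term with $l>t$ is strictly smaller than the term with $l=t$. Hence $F_L=F_t$ near such a point $x$.

Consider a modified run of the method in which the $t$-th query is answered using $F_t$. Let $x_1,\dots,x_q$ be its query points and $x_L$ its output. The point $x_t$ depends only on $J_1,\dots,J_{t-1}$ and on the internal randomness, so $\EE\,|x_t|(J_t)\le1/N$. By Markov's inequality, with probability at least $1-L/(2\tau N)=1/2$ we have $|x_t|(J_t)<2\tau$ for all $t\le L$. On this event the modified run coincides with the true one, and $F_L(x_L)\ge\frac12-\tau-L\tau=\frac38-\tau$. The unit mass at the leaf $J_L$ has value $-\tau$. The second assertion follows by fixing a suitable branch.

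\medskip\noindent\emph{Regularization.} Set $N=2^m+1$, $L=1600Nm^2$, and $\tau=1/L$. For an interval $J$, let $\Delta_J$ be the set of probability vectors supported on $J$, and define
\[
p_J(x)=\tfrac12\dist(x,\Delta_J)\in[0,1],\qquad\psi(J)=\min_{x\in\cX}\,\{r(x)+p_J(x)\}.
\]
Distances are measured in the norm $\|\cdot\|$. We first find a part of the tree where the regularizer has almost no preference.

\begin{claim}\label{cl:flat}
Some interval $J$ has children $J_1,\dots,J_N$ with $\psi(J_a)\le\psi(J)+\tau$ for all $a$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:flat}]
Otherwise $\psi$ increases by more than $L\tau=1$ along some branch. This is impossible, since $\min r\le\psi\le\min r+1$.
\end{proof}

Fix such an interval. Suppose that for some $a$, every minimizer of $r+p_{J_a}$ satisfies $p_{J_a}\ge0.01$. Then the instance in which every loss equals $p_{J_a}$ proves the assertion. We may therefore choose, for each $a$, a minimizer $y_a$ of $r+p_{J_a}$ with $p_{J_a}(y_a)<0.01$. Since $\|y_a\|_1\le1$, it follows that
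\begin{equation}\label{eq:diag}
y_a(J_a)\ge0.96\qquad\text{and}\qquad\sum_{b\ne a}|y_a(J_b)|\le0.04 .
\end{equation}
For a nonempty set $A\subseteq\{1,\dots,N\}$, define the convex $1$-Lipschitz loss
\[
f(x,A)=p_J(x)+\tfrac12\dist(x,K_A),\qquad\text{where}\quad K_A=\conv\{y_a:a\in A\}.
\]
As in \cite{Feldman}, the data are random subsets. Draw an index $a^*$ uniformly. Under $P$, the set $A$ contains $a^*$, and it contains every other index independently with probability $1/2$. Let $A_1,\dots,A_m$ be the sample, let $\hat x$ be the output of the regularized ERM, and set $T=\bigcap_iA_i$.

\begin{claim}\label{cl:interp}
There is a probability vector $\lambda\in\R^N$ with $\|\hat x-\sum_a\lambda_ay_a\|\le2m\tau$ and $\lambda(T)\ge0.99$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:interp}]
Compare $\hat x$ with $y_{a^*}$, which lies in every $K_{A_i}$. Using $p_J\le p_{J_{a^*}}$ and Claim~\ref{cl:flat}, we obtain
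\[
\psi(J)+\frac1{2m}\sum_{i=1}^m\dist(\hat x,K_{A_i})\le f_S(\hat x)+r(\hat x)\le p_J(y_{a^*})+r(y_{a^*})\le\psi(J)+\tau .
\]
Hence for each $i$ there is a probability vector $\lambda^i$, supported on $A_i$, with $\|\hat x-\sum_a\lambda^i_ay_a\|\le2m\tau$. By \eqref{eq:diag}, every $\mu\in\R^N$ satisfies
\[
0.92\,\|\mu\|_1\le\sum_b\Big|\sum_a\mu_ay_a(J_b)\Big|\le2N\Big\|\sum_a\mu_ay_a\Big\|.
\]
Taking $\mu=\lambda^1-\lambda^i$ gives $\lambda^1(A_i^c)\le\|\lambda^1-\lambda^i\|_1\le16Nm\tau$. Summing over $i$ yields $\lambda^1(T^c)\le16Nm^2\tau=0.01$. Thus $\lambda=\lambda^1$ has the required properties.
\end{proof}

The event $|T|=2$ has probability $(1-2^{-m})^{2^m-1}\ge1/e$. On this event some $b\in T$ has $\lambda_b\ge0.495$. We choose $\lambda$ and $b$ as functions of the sample and of $\hat x$. Given these, $a^*$ is uniformly distributed on $T$. Hence, with probability at least $1/(2e)>1/6$, we have both $|T|=2$ and $b\ne a^*$. In that case \eqref{eq:diag} and Claim~\ref{cl:interp} give
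\[
\hat x(J_b)\ge0.96\lambda_b-0.04(1-\lambda_b)-4m\tau\ge0.45 .
\]
A fresh set $A$ omits $b$ with probability $1/2$. When it does, every $y\in K_A$ has $y(J_b)\le0.04$, and so $\dist(\hat x,K_A)\ge0.2$. Therefore $f(\hat x)\ge0.05$, whereas $f(y_{a^*})=p_J(y_{a^*})<0.01$. The third assertion follows by fixing a suitable $a^*$.
\end{proof}

Thus the sample complexity of mirror descent is not bounded by any function of the optimal sample complexity, even for centrally symmetric sets in finite dimensions. The same is true of regularized ERM.

\subsection{Illustration II: Agnostic Robust Classification.}\label{sec:robust}

Let $\cH$ be a class of functions from a set $W$ to $\{0,1\}$, with VC dimension $\nu\ge1$. To avoid questions of measurability, we take $W$ and $\cH$ to be countable. Each input $w\in W$ comes with an arbitrary nonempty set $U(w)\subseteq W$ of allowed perturbations. For a distribution $P$ on $W\times\{0,1\}$, the \emph{robust error} of a classifier $h\colon W\to\{0,1\}$ is
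\[
\err(h)=\PP_{(w,b)\sim P}\big(h(w')\ne b\ \text{ for some }w'\in U(w)\big).
\]
Robust errors need not converge uniformly over $\cH$ \cite{MHS}. They do, however, extend to convex Lipschitz losses on the convex hull of $\cH$.

\begin{cor}[Robust agnostic learning]\label{cor:robust}
There is a learner that takes $2m$ i.i.d.\ examples and returns a classifier $\hat h\colon W\to\{0,1\}$ with the following property. For every $P$ and every $\gamma\in(0,1)$, with probability at least $1-\gamma$,
\[
\err(\hat h)\le\inf_{h\in\cH}\err(h)+C\sqrt{\frac{\nu+\log(1/\gamma)}{m}},
\]
where $C$ is a numerical constant.
\end{cor}
\begin{proof}
We use two standard facts about a class of VC dimension $\nu$ \cite[Chapters 6 and 13]{BLM}. Its Rademacher averages at any $m$ points are $O(\sqrt{\nu/m})$. With probability $1-\gamma$, its empirical frequencies are uniformly within $O(\sqrt{(\nu+\log(1/\gamma))/m})$ of their means.

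Equip $\cX=\conv\,\cH$ with the supremum norm, so that $B\le1$. Point evaluations and their negatives form a norming set, and hence $\cR_m=O(\sqrt{\nu/m})$ by Lemma~\ref{lem:dual}. The loss
\[
f(x,(w,b))=\sup_{w'\in U(w)}|x(w')-b|
\]
is convex and $1$-Lipschitz, and $f(h)=\err(h)$ for $h\in\cH$. Apply Theorem~\ref{thm:hp} with $\eta=m^{-1/2}$ to the first $m$ examples. With probability $1-\gamma/2$, the resulting function $\hat x\colon W\to[0,1]$ satisfies
\[
f(\hat x)\le\inf_{h\in\cH}\err(h)+O\Big(\sqrt{(\nu+\log(1/\gamma))/m}\Big).
\]

It remains to round $\hat x$. For $s\in(0,1)$, set $h_s=\mathbf 1_{\{\hat x>s\}}$. On an example $(w,0)$, the thresholds $s$ for which $h_s$ makes a robust error form an interval of length $\sup_{U(w)}\hat x$. On an example $(w,1)$, they form an interval of length $1-\inf_{U(w)}\hat x$. In both cases the length equals the loss of $\hat x$. By Fubini's theorem,
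\[
\int_0^1\err(h_s)\,ds=f(\hat x),
\]
so $\err(h_s)\le f(\hat x)$ for some $s$. Among examples with a fixed label, the error sets of the classifiers $h_s$ are nested. No two examples with the same label can be shattered, and so these sets have VC dimension at most $2$. Let $\hat h$ be a classifier $h_s$ with the fewest robust errors on the last $m$ examples. Uniform convergence over $s$, at confidence level $\gamma/2$, completes the proof.
\end{proof}

The choice $U(w)=\{w\}$ gives ordinary agnostic classification, for which this rate is optimal \cite[Chapter 28]{SSBD}. Hence the bound of Corollary~\ref{cor:robust} cannot be improved in general.

\begin{thebibliography}{99}
\small

\bibitem{ACSZ} I. Aden-Ali, Y. Cherapanamjeri, A. Shetty, and N. Zhivotovskiy. Optimal PAC bounds without uniform convergence. In \emph{FOCS}, 2023.

\bibitem{ADS} F. Areces, J. C. Duchi, and M. Sommers. Random tilts to find stationary points in stochastic convex optimization. arXiv:2609.17798, 2026.

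\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BE} O. Bousquet and A. Elisseeff. Stability and generalization. \emph{J. Mach. Learn. Res.}, 2:499--526, 2002.

\bibitem{Breiman} L. Breiman. Bagging predictors. \emph{Machine Learning}, 24:123--140, 1996.

\bibitem{CLY} D. Carmon, R. Livni, and A. Yehudayoff. The sample complexity of ERMs in stochastic convex optimization. In \emph{AISTATS}, 2024.

\bibitem{DD} D. Davis and D. Drusvyatskiy. Graphical convergence of subgradients in nonconvex optimization and learning. \emph{Math. Oper. Res.}, 47, 2022. First posted on arXiv in 2018.

\bibitem{DKY} S. Dughmi, Y. Kalayci, and G. York. Is transductive learning equivalent to PAC learning? In \emph{ALT}, 2025.

\bibitem{Feldman} V. Feldman. Generalization of ERM in stochastic convex optimization: The dimension strikes back. In \emph{NIPS}, 2016.

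\bibitem{James} R. C. James. Nonreflexive spaces of type 2. \emph{Israel J. Math.}, 30:1--13, 1978.

\bibitem{Larsen} K. G. Larsen. Bagging is an optimal PAC learner. In \emph{COLT}, 2023.

\bibitem{LD} D. Levy and J. C. Duchi. Necessary and sufficient geometries for gradient methods. In \emph{NeurIPS}, 2019.

\bibitem{Montasser} O. Montasser. Bagging robustly learns VC classes with linear sample complexity. Preprint, 2026. Cited from memory.

\bibitem{MHS} O. Montasser, S. Hanneke, and N. Srebro. VC classes are adversarially robustly learnable, but only improperly. In \emph{COLT}, 2019.

\bibitem{NY} A. S. Nemirovsky and D. B. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{Pisier} G. Pisier. \emph{Martingales in Banach Spaces}. Cambridge University Press, 2016.

\bibitem{SSBD} S. Shalev-Shwartz and S. Ben-David. \emph{Understanding Machine Learning}. Cambridge University Press, 2014.

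\bibitem{SSSS} S. Shalev-Shwartz, O. Shamir, N. Srebro, and K. Sridharan. Stochastic convex optimization. In \emph{COLT}, 2009.

\bibitem{SBW} J. A. Soloff, R. F. Barber, and R. Willett. Bagging provides assumption-free stability. \emph{J. Mach. Learn. Res.}, 25, 2024.

\bibitem{SBW2} J. A. Soloff, R. F. Barber, and R. Willett. Stability via resampling: Statistical problems beyond the real line. Preprint, 2024.

\bibitem{SST} N. Srebro, K. Sridharan, and A. Tewari. On the universality of online mirror descent. In \emph{NIPS}, 2011.

\bibitem{Sridharan} K. Sridharan. \emph{Learning from an Optimization Viewpoint}. PhD thesis, Toyota Technological Institute at Chicago, 2012.

\bibitem{ST} K. Sridharan and A. Tewari. Convex games in Banach spaces. In \emph{COLT}, 2010.

\bibitem{Tsybakov} A. B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.

\end{thebibliography}

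\appendix
\section{Growth of the Rademacher Complexity.}\label{sec:growth}

The arguments in this appendix are standard. We include them to justify the explicit constants.

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Write $\rho_m=m\cR_m$. Taking $g_{m+1}=0$ shows $\rho_{m+1}\ge\rho_m$. The identity
\[
\sum_{i=1}^{m+1}\eps_ig_i=\frac1m\sum_{j=1}^{m+1}\sum_{i\ne j}\eps_ig_i
\]
and the sublinearity of $\sigma$ give $\rho_{m+1}\le\frac{m+1}m\rho_m$, that is, $\cR_{m+1}\le\cR_m$.

Next set $\kappa_k=\EE|\eps_1+\dots+\eps_k|$. Then $\kappa_3=3/2$, and the sharp Khintchine inequality gives $\kappa_k\ge\sqrt{k/2}$. Given $g_1,\dots,g_t$, repeat each functional $k$ times. In the resulting Rademacher sum, the coefficient of $g_i$ is distributed as $\eps_is_i$, where the variables $s_i\ge0$ are independent of the signs and have mean $\kappa_k$. Jensen's inequality in the $s_i$ yields
\begin{equation}\label{eq:repeat}
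\rho_{kt}\ge\kappa_k\,\rho_t .
\end{equation}
With $k=3$ and $t=m$, this reads $\cR_{3m}\ge\cR_m/2$. With $k=\lfloor m/t\rfloor\ge m/(2t)$, it gives $\rho_m\ge\rho_{kt}\ge\frac12\sqrt{m/t}\,\rho_t$, which is the bound $\cR_t\le2\sqrt{m/t}\,\cR_m$. Finally, Lemma~\ref{lem:dual} shows $\rho_1=B/2$, and \eqref{eq:repeat} with $t=1$ and $k=m$ gives $\cR_m\ge B/\sqrt{8m}$.
\end{proof}

\end{document}
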